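\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\numberwithin{equation}{section}

\newcommand{\step}[1]{\par\smallskip\noindent{\em Step #1.}}
\newcommand{\tri}{\mathcal{T}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Bis}{\mathcal{B}}
\newcommand{\Sym}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\Curl}{Curl}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\gen}{gen}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\err}{err}
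\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{Instance optimality of adaptive FEMs for $m$th-Laplace equations\\
with arbitrary marking parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Schedensack's mixed discretization of $(-1)^m\Delta^m u=f$ comes with an
adaptive algorithm that attains optimal algebraic rates if two marking
parameters are small. This paper proves that the same algorithm is instance
optimal: on every level, its error is bounded by a multiple of the smallest
error on any admissible triangulation with proportionally fewer new elements.
This holds for every order $m$, every polynomial degree, every bulk parameter
$\theta<1$, all parameters of the separate marking, and every simply connected
Lipschitz polygon. The proof also shows that the standard conforming adaptive
FEM with D\"orfler marking is instance optimal for every $\theta<1$ in every
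space dimension.
\end{abstract}

\noindent{\small\textbf{Keywords} polyharmonic equation, mixed FEM, adaptive
FEM, instance optimality, D\"orfler marking, separate marking}

\noindent{\small\textbf{AMS subject classification} 35J30, 65N12, 65N30, 65N50}

\section{Introduction}

This paper is concerned with the adaptive approximation of the solution
$u\in H^m_0(\Omega)$ of
\begin{align}\label{e:pde}
 (-1)^m\Delta^m u=f
\end{align}
on a simply connected polygon. Schedensack \cite{Sch16} splits a symmetric
tensor field $\varphi$ with $(-1)^m\ddiv^m\varphi=f$ into $\sigma=D^mu$ and
$\sym\Curl\alpha$, and approximates $\sigma$ and $\alpha$ by piecewise
polynomials of degrees $k$ and $k+1$. The method generalizes the
Crouzeix--Raviart and Morley FEMs. Its adaptive version alternates between
D\"orfler marking with a bulk parameter $\theta$ and a data approximation step,
and a parameter $\kappa$ decides between the two. The main result
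\cite[Theorem~6.4]{Sch16} asserts optimal algebraic convergence rates for
sufficiently small $\theta$ and $\kappa$. The identity $\sigma=D^mu$ is proved
there under an additional assumption on the domain.

Let $n(\tri)$ count the bisections that lead from the initial triangulation to
$\tri$. Theorem~\ref{t:main} below proves that the output
$(\tri_\ell,\sigma_\ell,\alpha_\ell)$ of the unchanged algorithm satisfies
\begin{equation}\label{e:intro}
\begin{aligned}
 &\|D^mu-\sigma_\ell\|+\|\sym\Curl(\alpha-\alpha_\ell)\|\\
 &\qquad\le C\min_{C\,n(\tri)\le n(\tri_\ell)}
 \big(\|D^mu-\sigma_\tri\|+\|\sym\Curl(\alpha-\alpha_\tri)\|\big)
\end{aligned}
\end{equation}
for all $0<\theta<1$ and all $\kappa>0$. The constant $C$ is independent of the
level and of the data. There is no oscillation term, no approximation class,
and no additional assumption on the domain. This property is called
\emph{instance optimality}. It implies all optimal algebraic rates, and it
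remains informative if the best error decays irregularly or faster than
algebraically.

Instance optimality is known for algorithms with coarsening \cite{BDD04}.
Without coarsening, Diening, Kreuzer, and Stevenson \cite{DKS16} proved it for a
modified maximum strategy for the two-dimensional Poisson problem; see
\cite{KS16,IP21} for non-conforming and higher-order elements. For D\"orfler
marking, the theory of \cite{Ste07,CKNS08,CFPP14,CR17} yields optimal rates for
small $\theta$, and its axioms do not suffice for large $\theta$ \cite{DK21}.
The closest result is due to Diening and Storn \cite{DS26}, who recently proved
optimal \emph{rates} for all $\theta<1$ for conforming elements and the Poisson
problem. Li \cite{Li26} proved optimal rates for maximum marking with an
interior node property in any dimension. The analysis below includes conforming
elements and strengthens both results to instance optimality, the second one for
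linear elements. Instance optimality without coarsening appears to be new for
D\"orfler marking even if $\theta$ is small, and for any marking if $d\ge3$.

The proof has two main ingredients. Theorem~\ref{t:local} bounds the estimator
on any set of elements by the local \emph{best-approximation} errors nearby,
plus an arbitrarily small fraction of the global error. As in \cite{DS26}, this
allows every $\theta<1$ at the price of a larger comparison set. The second
ingredient is a counting argument. It compares the marked set with those
elements that are bisected in the competing triangulation \emph{and} are
bisected by the algorithm within a fixed number of steps. Each bisection of the
competitor is then charged only a bounded number of times. Common coarsenings of
two triangulations also appear, in a different argument, in \cite{DKS16}.

Section~\ref{s:notation} fixes the notation, and Section~\ref{s:tensor} studies
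the kernel of $\sym\Curl$. Section~\ref{s:weak} recalls the discretization.
Section~\ref{s:afem} states and proves instance optimality.

Throughout, $\Omega\subseteq\R^d$ is a bounded polyhedral Lipschitz domain.
Whenever $\sym\Curl$ occurs, $d=2$ and $\Omega$ is simply connected. The scalar
product and norm of $L^2(\Omega)$ are $(\bullet,\bullet)$ and $\|\bullet\|$.
The constants hidden in $\lesssim$ and $\approx$ may depend on the initial
triangulation, the differential operator, the polynomial degree, and the
parameters of the algorithm. They never depend on the data or on the refinement.

\section{Notation}\label{s:notation}

This section collects notation for tensors and facts on bisection.

Let $\Sym(\ell)$ denote the symmetric $\ell$-tensors over $\R^2$ and $\sym$ the
orthogonal projection onto them. For a multi-index $J\in\{1,2\}^{m-1}$, set
\[
 (\Curl\beta)_{J1}:=-\partial_2\beta_J,\qquad
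 (\Curl\beta)_{J2}:=\partial_1\beta_J,\qquad
 (\curl\tau)_J:=\partial_1\tau_{J2}-\partial_2\tau_{J1}.
\]
A field $\beta$ with values in $\Sym(\ell)$ is identified with
$\beta(x;\xi):=\sum\beta_{j_1\dots j_\ell}(x)\,\xi_{j_1}\cdots\xi_{j_\ell}$,
which is a homogeneous polynomial in $\xi$. Then
\begin{align}\label{e:symbol}
 (\sym\Curl\beta)(x;\xi)=(\xi_2\partial_1-\xi_1\partial_2)\beta(x;\xi).
\end{align}

Let $\tri_0$ be a regular triangulation of $\Omega$ into closed simplices with
the initial condition of \cite{Ste08}. For $d=2$ this is the condition of
\cite{Sch16}: an interior edge is the refinement edge of both adjacent triangles
or of neither. Let $\mathfrak F$ be the set of all simplices generated from
$\tri_0$ by newest-vertex bisection, and let $\TT$ be the set of all regular
(\emph{admissible}) triangulations formed from them. A simplex
$K\in\mathfrak F$ of generation $\gen(K)=j$ has the size
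$h_K:=|K|^{1/d}\approx h_j:=2^{-j/d}$. The set $\Bis(\tri)$ consists of the
simplices that were bisected to obtain $\tri$, so that
\[
 n(\tri):=\card(\tri)-\card(\tri_0)=\card(\Bis(\tri)).
\]
The following facts are standard \cite{BDD04,Ste08}.
\begin{itemize}
\item[(T1)] $\mathfrak F$ is shape-regular. The generations of two intersecting
 simplices of any $\tri\in\TT$ differ by at most a constant $g_0\ge1$.
\item[(T2)] The simplices of generation $j$ form a triangulation
 $\mathcal U_j\in\TT$. For $\mathcal M\subseteq\tri\in\TT$ there is a smallest
 admissible refinement $\mathtt{Refine}(\tri,\mathcal M)$ in which all of
 $\mathcal M$ is bisected. The overlay $\tri\otimes\tri'$, with bisected set
 $\Bis(\tri)\cup\Bis(\tri')$, is admissible.
\item[(T3)] If $\tri$ results from $\tri_0$ by successive calls of
 $\mathtt{Refine}$ with marked sets $\mathcal M_i$, then
 $n(\tri)\lesssim\sum_i\card(\mathcal M_i)$.
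\end{itemize}
By minimality, calls of $\mathtt{Refine}$ that start from $\tri_0$ and mark only
members of $\Bis(\tri)\cap\Bis(\tri')$ bisect only members of this set. Hence it
is the bisected set of some $\tri\wedge\tri'\in\TT$.

Call $K,K'\in\mathfrak F$ adjacent if $K\cap K'\ne\emptyset$ and
$|\gen(K)-\gen(K')|\le1$. This defines a connected graph of bounded degree, with
graph distance $\dist$. Passing through the ancestors of the finer simplex shows
\begin{align}\label{e:dist}
 \dist(K,K')\le\max\{1,|\gen(K)-\gen(K')|\}\qquad\text{if }K\cap K'\neq\emptyset.
\end{align}
For $\mathcal S\subseteq\tri$, let
$\mathcal N_r(\mathcal S):=\{K\in\tri\mid\dist(K,\mathcal S)\le r\}$. The bounded
degree implies
\begin{align}\label{e:ball}
 \card(\mathcal N_r(\mathcal S))\le C(r)\card(\mathcal S).
\end{align}
Finally, $\Pi_\tri$ is the $L^2$ projection onto the piecewise polynomials
$P_k(\tri)$ of degree at most $k$, $h_\tri$ is the piecewise constant mesh-size,
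and $\tn{v}_\tri^2:=\|h_\tri^{-1}v\|^2+\|Dv\|^2$. For an elementwise quantity
such as $\mu$, write $\mu^2(\mathcal S):=\sum_{K\in\mathcal S}\mu^2(K)$.

\section{Results for tensor-valued functions}\label{s:tensor}

This section proves that finite element functions control the kernel of
$\sym\Curl$ uniformly on all admissible triangulations.

Equip $V:=H^1(\Omega;\Sym(m-1))$ with the scalar product
$b(v,w):=(Dv,Dw)+\int_\Omega v\,dx:\int_\Omega w\,dx$. Let $Z\subseteq V$ be the
kernel of $\sym\Curl$ and $Y$ its $b$-orthogonal complement. This is the space
$Y$ of \cite{Sch16}, and the Korn inequality \cite[Theorem~3.2]{Sch16} reads
\begin{align}\label{e:korn}
 \|v\|_{H^1(\Omega)}\lesssim\|\sym\Curl v\|\qquad\text{for all }v\in Y.
\end{align}

\begin{lemma}[structure of the kernel]\label{l:kernel}
(a) The elements of $Z$ are polynomials of degree at most $m-1$.

(b) Let $w(x;\xi)\neq0$ be a real polynomial, homogeneous in $\xi$, with
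$(\xi_2\partial_1-\xi_1\partial_2)w=0$, and let
$\zeta\in\mathbb C^2\setminus\{0\}$. Then there is a univariate polynomial
$q\ne0$, real if $\zeta$ is real, such that every linear functional that
annihilates $w(\bullet;\xi)$ for all $\xi\in\R^2$ also annihilates
$x\mapsto q(x\cdot\zeta)$.
\end{lemma}

\begin{proof}
(a) Write $z\in Z$ as $\sum_{s=0}^{m-1}z_s\xi_1^s\xi_2^{m-1-s}$ and set
$z_{-1}=z_m=0$. By \eqref{e:symbol}, $\partial_1z_s=\partial_2z_{s-1}$ for
$0\le s\le m$. Hence $\partial_1^{s+1}z_s=0=\partial_2^{m-s}z_s$, and so
$D^mz_s=0$.

(b) Write $w=(\zeta_2\xi_1-\zeta_1\xi_2)^j\widetilde w$ with a polynomial
$\widetilde w$ and maximal $j$. Homogeneity implies
$\widetilde w(\bullet;\zeta)\ne0$. The differential equation and the conditions
on the functionals are polynomial identities in $\xi$. They therefore carry over
to $\widetilde w$ and hold at $\xi=\zeta$. In particular,
$\widetilde w(\bullet;\zeta)$ is annihilated by
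$\zeta_2\partial_1-\zeta_1\partial_2$ and so has the form $q(x\cdot\zeta)$.
\end{proof}

Let $V_h(\tri):=P_{k+1}(\tri;\Sym(m-1))\cap V$, and let $Z(\tri)$ be the
$b$-orthogonal complement in $Z$ of $\{z\in Z\mid b(z,V_h(\tri))=0\}$. The next
theorem is immediate for $k\ge m-2$, because then $Z\subseteq V_h(\tri)$. For
$k<m-2$ it is needed because a quasi-interpolant of a function in $Y$ cannot in
general be brought into $V_h(\tri)\cap Y$ by subtracting an element of $Z$. This
point is not discussed in the proof of \cite[Theorem~6.7]{Sch16}, which is not
used below.

\begin{theorem}[discrete control of the kernel]\label{t:kernel}
Any $\tri\in\TT$ and $z\in Z(\tri)$ satisfy
\[
 \|z\|_{H^1(\Omega)}\lesssim s_\tri(z):=
 \sup\big\{b(z,v)\;\big|\;v\in V_h(\tri),\ z'\in Z,\
 \|z'\|_{H^1(\Omega)}+\tn{v-z'}_\tri\le1\big\}.
\]
\end{theorem}

\begin{proof}
For each fixed $\tri$, $s_\tri$ is a norm on the finite-dimensional space
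$Z(\tri)$. If the assertion fails, there are therefore pairwise distinct
$\tri^{(i)}\in\TT$ and $z_i\in Z$ with $z_i\to z\ne0$ and
$s_{\tri^{(i)}}(z_i)\to0$. The choice $v=z'$ shows that $z$ is $b$-orthogonal to
all affine elements of $Z$. In particular $\int_\Omega z\,dx=0$, and it suffices
to prove that $z$ is affine.

\step{1} This step constructs a limit mesh.
After a diagonal selection, each $K\in\mathfrak F$ belongs either to all or to
none of the $\tri^{(i)}$ with large $i$. Let $\tri_\infty$ consist of the
triangles of the first kind. If $\tri_\infty$ were empty, the maximal mesh-size
would tend to zero. The choice $z'=z$, with $v$ the nodal interpolant of $z$,
would then give $b(z,z)=0$.

By (T1), all neighbours in $\tri^{(i)}$ of a given $K\in\tri_\infty$ belong to
$\tri_\infty$ for large $i$. If $\tri_\infty$ were finite, it would thus equal
$\tri^{(i)}$ for all large $i$. Hence $\tri_\infty$ has infinitely many vertices
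$p$, and no accumulation point of them lies in a triangle of $\tri_\infty$. The
patch $\omega_p$ and the piecewise affine hat function $\psi_p$ in $\tri^{(i)}$
are eventually independent of $i$. The choice $z'=0$, with $v$ equal to $\psi_p$
times a constant tensor, yields
\begin{align}\label{e:hats}
 (\nabla z(\bullet;\xi),\nabla\psi_p)=0
 \qquad\text{for all }\xi\in\R^2\text{ and all vertices }p\text{ of }\tri_\infty.
\end{align}

\step{2} Suppose that infinitely many $p$ lie on $\partial\Omega$. Then
infinitely many lie in the relative interior of one boundary edge $E$ of
$\tri_0$, with normal $\nu$. If $z$ is not constant, apply
Lemma~\ref{l:kernel}(b) to $w=z-z(0)$ and $\zeta=(1,\mathrm i)$. The resulting
$q\ne0$ satisfies $q(0)=0$. Since $q(x_1+\mathrm ix_2)$ is harmonic,
\eqref{e:hats} and an integration by parts give
\[
 (\nu_1+\mathrm i\nu_2)\int_E q'(x_1+\mathrm ix_2)\,\psi_p\,ds=0
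\]
for these $p$. The real and imaginary parts of $q'$ therefore have infinitely
many zeros on $E$. Thus $q'=0$, a contradiction. Hence $z$ is constant in this
case.

\step{3} Suppose from now on that only finitely many $p$ lie on
$\partial\Omega$. This step finds a point $x_0$, a vector
$\zeta\in\R^2\setminus\{0\}$, and a sequence of interior vertices $p$ whose
patches shrink to $x_0$ and satisfy
\begin{align}\label{e:halfplane}
 \omega_p\subseteq\{x\mid(x-x_0)\cdot\zeta\ge0\}.
\end{align}

Assume first that infinitely many $p$ lie in the interior of one $K_0\in\tri_0$,
and let $x_0$ be an accumulation point of them. An affine map takes $K_0$ to a
right isosceles triangle and its refinement edge to the hypotenuse. It takes all
descendants of $K_0$ to right isosceles triangles. Their edges have only four
directions. Two triangles meet at each boundary vertex of $\omega_p$, and their
angles in the image are at most $\pi/2$, so $\omega_p$ is convex. Since
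$x_0\notin\omega_p$, the inner normal $\zeta$ of one of its edges satisfies
\eqref{e:halfplane}. One such normal occurs infinitely often.

Otherwise, all but finitely many $p$ lie on interior edges of $\tri_0$. Let
$x_0$ be an accumulation point. The vertices of a triangle are not collinear, so
$x_0$ is a vertex of $\tri_0$. Call the edges of $\tri_0$ at $x_0$ rays. Every
triangle of $\tri_\infty$ sufficiently close to $x_0$ has vertices, different
from $x_0$, on both rays of its ancestor $K_0\in\tri_0$. If $K_0$ contains such
triangles arbitrarily close to $x_0$, then both of its rays are interior edges,
and the neighbours of $K_0$ across them contain such triangles as well. Hence
$x_0\in\Omega$, and this applies to every $K_0\in\tri_0$ at $x_0$.

A bisection of the edge of $K_0$ opposite to $x_0$ would separate the two rays.
The refinement edge of $K_0$ is therefore a ray. By the initial condition, the
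triangles of $\tri_0$ at $x_0$ form pairs with a common refinement edge. There
are at least two pairs, so one pair has a total angle of at most $\pi$ at $x_0$.
The vertices on its common ray satisfy \eqref{e:halfplane}.

\step{4} By \eqref{e:hats}, $(\Delta z(\bullet;\xi),\psi_p)=0$ for all interior
$p$. If $\Delta z\neq0$, Lemma~\ref{l:kernel}(b) with $w=\Delta z$ gives a real
$q\ne0$ with $\int_\Omega q(x\cdot\zeta)\psi_p\,dx=0$. But $q$ has a strict sign
on some open interval with left endpoint $x_0\cdot\zeta$, which contradicts
Step~3. Hence $\Delta z=0$. For real $\xi\neq0$, \eqref{e:symbol} shows that
$z(\bullet;\xi)$ is a polynomial in $x\cdot\xi$. Since it is harmonic, it is
affine.
\end{proof}

\section{Weak formulation and discretization}\label{s:weak}

This section recalls the mixed method and writes it in a form that also covers
conforming FEMs for second-order problems.

\subsection{Helmholtz decomposition}

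The following theorem is \cite[Theorem~4.4]{Sch16} without
\cite[Assumption~4.2]{Sch16}. Decompositions of this kind are by now known in
greater generality, see \cite{CH18,AH21}. A short proof is included for
completeness.

\begin{theorem}[Helmholtz decomposition]\label{t:helmholtz}
The orthogonal decomposition
$L^2(\Omega;\Sym(m))=D^mH^m_0(\Omega)\oplus\sym\Curl Y$ holds.
\end{theorem}

\begin{proof}
Both spaces are closed, the second one by \eqref{e:korn}, and an integration by
parts shows their orthogonality. Let $\tau\in L^2(\Omega;\Sym(m))$ be orthogonal
to $\sym\Curl Y=\sym\Curl V$ and extend it by zero. Since $\tau$ and $\curl\tau$
are symmetric, $\curl\tau=0$ in $\R^2$. Hence $\tau=D\tau'$ with
$\tau'\in H^1_{\rm loc}(\R^2)$. The exterior of $\Omega$ is connected, so
$\tau'$ can be normalized to vanish there. The symmetry of $\tau$ then implies
that $\tau'$ is symmetric and, if $m\geq2$, that $\curl\tau'=0$. Induction gives
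$\tau=D^mv$ for some $v\in H^m(\R^2)$ supported in $\overline\Omega$. Since
$\Omega$ is Lipschitz, $v\in H^m_0(\Omega)$.
\end{proof}

\subsection{Discretization}

The analysis treats two settings at once.
\begin{itemize}
\item[(I)] \emph{$m$th-Laplace equation.} The spaces $V$, $Z$, $Y$ are those of
 Section~\ref{s:tensor}, $L:=\sym\Curl$, $\varphi\in L^2(\Omega;\Sym(m))$, and
 $g:=0$.
\item[(II)] \emph{Second-order problems.} Here $d\ge2$,
 $V=Y:=H^1_0(\Omega;\R^{d'})$, and $Z:=\{0\}$. The operator is $Lv:=A\,Dv$,
 where the linear map $A$ is constant on each simplex of $\tri_0$ and
 $\|Dv\|\lesssim\|Lv\|$ on $V$. The data $\varphi$ and $g$ are square
 integrable. This includes the Poisson problem and linear elasticity.
\end{itemize}
Let $V_h(\tri)$ consist of the functions in $V$ that are piecewise polynomials
of degree at most $k+1$, and set $Y_h(\tri):=V_h(\tri)\cap Y$. Define
$\alpha\in Y$ and $\alpha_\tri\in Y_h(\tri)$ by
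\begin{equation}\label{e:problem}
\begin{aligned}
 (L\alpha,Lv)&=(\varphi,Lv)+(g,v)&&\text{for all }v\in Y,\\
 (L\alpha_\tri,Lv)&=(\varphi,Lv)+(g,v)&&\text{for all }v\in Y_h(\tri),
\end{aligned}
\end{equation}
and set $\sigma:=\varphi-L\alpha$ and
$\sigma_\tri:=\Pi_\tri\varphi-L\alpha_\tri$. The first equation holds for all
$v\in V$. With $\mu(K):=\|\varphi-\Pi_\tri\varphi\|_{L^2(K)}$ and
$\osc(K):=h_K\|g-\Pi_\tri g\|_{L^2(K)}$, the error is
\[
 \err^2(\tri):=\|L(\alpha-\alpha_\tri)\|^2+\mu^2(\tri)+\osc^2(\tri).
\]

In setting (I), $(\sigma_\tri,\alpha_\tri)$ is the solution of the mixed method
of \cite{Sch16},
\[
 (\sigma_\tri+\sym\Curl\alpha_\tri,\tau_h)=(\varphi,\tau_h),\qquad
 (\sigma_\tri,\sym\Curl\beta_h)=0
\]
for all $\tau_h\in P_k(\tri;\Sym(m))$ and $\beta_h\in Y_h(\tri)$. That method
sees only the symmetric part of the datum, so the symmetry of $\varphi$ is no
restriction. If $(-1)^m\ddiv^m\varphi=f$, Theorem~\ref{t:helmholtz} shows
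$\sigma=D^mu$ for the solution of \eqref{e:pde}. The identity
$\sigma-\sigma_\tri=(\varphi-\Pi_\tri\varphi)-L(\alpha-\alpha_\tri)$ gives
\begin{align}\label{e:err}
 \err(\tri)\approx\|\sigma-\sigma_\tri\|+\|\sym\Curl(\alpha-\alpha_\tri)\|.
\end{align}
In setting (II) with $\varphi=0$, $\err$ is the usual total error of the
conforming FEM.

\section{Adaptive algorithm}\label{s:afem}

This section states the main result and proves it in
Subsections~\ref{ss:rel}--\ref{ss:proof}. All statements hold in both settings
unless specified otherwise.

\subsection{Adaptive algorithm and instance optimality}

An elementwise integration by parts represents the residual as
\[
 \Res(v):=(\sigma_\tri,Lv)+(g,v)
 =\sum_{K\in\tri}(r_K,v)_{L^2(K)}+\sum_E(j_E,v)_{L^2(E)}\qquad(v\in V).
\]
Here $E$ runs over the faces of $\tri$, with $j_E:=0$ on $\partial\Omega$ in
setting (II). Define
\[
 \lambda^2(\tri,K):=h_K^2\|r_K\|_{L^2(K)}^2
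   +h_K\sum_{E\subseteq\partial K}\|j_E\|_{L^2(E)}^2,
\]
$\lambda(\tri):=\lambda(\tri,\tri)$, and
$\eta^2(\tri):=\lambda^2(\tri)+\mu^2(\tri)$. In setting (I),
$r_K=-\curl\sigma_\tri$ and $j_E$ is the tangential jump of $\sigma_\tri$, so
these are the estimators of \cite{Sch16}. A subscript $\ell$ refers to
$\tri_\ell$.

\begin{algorithm}[{\cite[Algorithm~6.1]{Sch16}}]\label{a:afem}
Given $\tri_0$, $0<\theta<1$, $\kappa>0$, and $0<\rho<1$, compute for
$\ell=0,1,2,\dots$ the discrete solution and the estimators on $\tri_\ell$, and
continue as follows.
\begin{itemize}
\item[(A)] If $\mu_\ell^2\le\kappa\lambda_\ell^2$, choose
 $\mathcal M_\ell\subseteq\tri_\ell$ with
 $\theta\lambda_\ell^2\le\lambda^2(\tri_\ell,\mathcal M_\ell)$ and of minimal
 cardinality up to a fixed factor. Set
 $\tri_{\ell+1}:=\mathtt{Refine}(\tri_\ell,\mathcal M_\ell)$.
\item[(B)] Otherwise set
 $\tri_{\ell+1}:=\tri_\ell\otimes\mathcal D(\rho\mu_\ell^2)$, where the data
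 approximation $\mathcal D(t)\in\TT$ satisfies $\mu^2(\mathcal D(t))\le t$.
\end{itemize}
\end{algorithm}

In setting (II) with $\varphi=0$, case (B) never occurs, and this is the
standard adaptive FEM. The routine $\mathcal D$ has to satisfy the following
counterpart of the rate assumption (B1) in \cite{Sch16}.

\begin{assumption}[near-best data approximation]\label{as:data}
$\mathcal D(t')$ refines $\mathcal D(t)$ for $t'\le t$. There is $c_D>0$ such
that $n(\mathcal D(t))\lesssim n(\tri)$ for all $\tri\in\TT$ with
$\mu^2(\tri)\le c_Dt$.
\end{assumption}

This holds for the routine \texttt{Approx} proposed in \cite{Sch16}, that is,
the thresholding second algorithm of \cite{BD04} followed by completion. For a
subadditive functional such as $\mu^2$, that algorithm reaches the tolerance $t$
with at most a fixed multiple of the number of bisections in any partition with
error at most $c_Dt$ \cite{BD04,BDD04}. Completion costs a constant factor by
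(T3). The tolerance only decides when the greedy loop stops, so the outputs are
nested.

\begin{theorem}[instance optimality of AFEM]\label{t:main}
Consider setting (I) with any $m\ge1$, or setting (II). Let $k\ge0$,
$0<\theta<1$, $\kappa>0$, and $0<\rho<1$ be arbitrary, and let $\mathcal D$
satisfy Assumption~\ref{as:data}. There is a constant $C\ge1$, independent of
the data, such that the output of Algorithm~\ref{a:afem} satisfies
\[
 \err(\tri_\ell)\le C\err(\tri)
 \qquad\text{for all }\ell\in\mathbb N_0\text{ and all }\tri\in\TT
 \text{ with }C\,n(\tri)\le n(\tri_\ell).
\]
\end{theorem}

Together with \eqref{e:err}, this proves \eqref{e:intro}.

\subsection{Error representation and reliability}\label{ss:rel}

Let $P$ be the $b$-orthogonal projection onto $Z$, with $P=0$ in setting (II).
By \eqref{e:korn},
\[
 \langle v,w\rangle:=(Lv,Lw)+b(Pv,Pw)
\]
is a scalar product on $V$ whose norm $\|\bullet\|_V$ is equivalent to the $H^1$
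norm. From now on, orthogonality and adjoints refer to it. Since
$\langle z,v\rangle=b(z,v)$ for $z\in Z$, the projection $P$ remains orthogonal
and $Y=Z^\perp$. Let $G$ be the orthogonal projection onto $V_h(\tri)$, and let
the superscript $+$ denote the Moore--Penrose inverse.

\begin{lemma}[error representation and reliability]\label{l:rel}
(a) The spectrum of $PGP$ lies in $\{0\}\cup[\gamma,1]$ with $\gamma>0$
independent of $\tri$. The operator $X:=(1-G(PGP)^+)(1-G)$ satisfies
$\alpha-\alpha_\tri=X(\alpha-v)$ for all $v\in V_h(\tri)$.

(b) It holds that $\err(\tri)\lesssim\eta(\tri)$.
\end{lemma}

\begin{proof}
(a) The orthogonal complement of the kernel of $PGP$ is $Z(\tri)$. Since
$b(z,v)=\langle Gz,v\rangle$ for $v\in V_h(\tri)$, Theorem~\ref{t:kernel} gives
$\|z\|_V^2\lesssim\|Gz\|_V^2=\langle PGPz,z\rangle$ for $z\in Z(\tri)$.

The space $V_h(\tri)$ is the orthogonal sum of $Y_h(\tri)$ and $GZ$, and the
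projection onto $GZ$ is $G(PGP)^+G$. By \eqref{e:problem}, $\alpha_\tri$ is the
orthogonal projection of $\alpha$ onto $Y_h(\tri)$. Hence
$\alpha-\alpha_\tri=(1-G)\alpha+G(PGP)^+G\alpha$. This equals $X\alpha$ because
$(PGP)^+\alpha=0$. Finally, $X$ vanishes on $V_h(\tri)$.

(b) The trace inequality gives $|\Res(v)|\lesssim\lambda(\tri)\tn{v}_\tri$ for
$v\in V$. Since $\Res$ vanishes on $Y_h(\tri)$, there is $z\in Z(\tri)$ with
$\Res=\langle z,\bullet\rangle$ on $V_h(\tri)$. Since $\Res$ also vanishes on
$Z$,
\[
 \langle z,v\rangle=\Res(v-z')\lesssim\lambda(\tri)\tn{v-z'}_\tri
 \qquad\text{for all }v\in V_h(\tri),\ z'\in Z.
\]
Theorem~\ref{t:kernel} yields $\|z\|_V\lesssim\lambda(\tri)$. With the
quasi-interpolation $I$ of \cite{SZ90}, any $v\in V$ thus satisfies
$\Res(v)=\Res(v-Iv)+\langle z,Iv\rangle\lesssim\lambda(\tri)\|v\|_V$.
Moreover, \eqref{e:problem} and $\alpha-\alpha_\tri\in Y$ imply
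\begin{align}\label{e:res}
 \Res(v)=\langle\alpha-\alpha_\tri,v\rangle-(\varphi-\Pi_\tri\varphi,Lv)
 \qquad\text{for all }v\in V.
\end{align}
The choice $v=\alpha-\alpha_\tri$ and $\osc(\tri)\le\lambda(\tri)$ conclude the
proof.
\end{proof}

\subsection{Almost locality of the error operator}

This subsection shows that $X$ is nearly a band matrix in a multilevel frame.
The frame is of the classical local BPX type \cite{DK92,CNX12}. Decay by
polynomial approximation is an idea from \cite{DMS84}, and related compression
arguments underlie adaptive wavelet methods \cite{CDD01}.

Fix $\tri\in\TT$ and set $\tri^j:=\tri\wedge\mathcal U_j$. Any
$K\in\tri\cup\Bis(\tri)$ of generation $j$ belongs to $\tri^j$. Let $V_K$ be the
span of the Lagrange basis functions of $V_h(\tri^j)$ with nodes in $K$. For
$K\in\tri$, let $H_K$ consist of all functions in $V$ that are supported in the
union of the simplices of $\tri$ that meet $K$. Both spaces carry the norm
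$|v|_K^2:=h_K^{-2}\|v\|^2+\|Dv\|^2$. Define the Hilbert sum
\[
 \mathcal H:=\bigoplus_{K\in\tri\cup\Bis(\tri)}V_K\ \oplus\ \bigoplus_{K\in\tri}H_K
\]
with norm $|\bullet|$. Let $\Lambda$ be the projection onto the first summand,
and let $\Phi:\mathcal H\to V$ add up all components.

An operator on $\mathcal H$ has \emph{bandwidth} $r$ if it does not couple
components that belong to simplices $K,K'$ with $\dist(K,K')>r$. A family of
operators, indexed by $\tri\in\TT$, is \emph{almost local} if it is uniformly
bounded and has the following property: for every $\varepsilon>0$ there is $r$,
independent of $\tri$, such that each member is within $\varepsilon$ in operator
norm of an operator of bandwidth $r$. Sums, products, and uniform limits of
almost local families are almost local.

\begin{lemma}[multilevel frame]\label{l:frame}
The families $\Phi^*\Phi$ and $\Phi^*P\Phi$ are almost local. Any
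$v\in V_h(\tri)$ can be written as $v=\Phi\Lambda x$ with $|x|\lesssim\|v\|_V$.
\end{lemma}

\begin{proof}
Let $\mathcal H_j$ collect the components of generation $j$. Their supports have
bounded overlap, so
\begin{align}\label{e:level}
 h_j^{-1}\|\Phi x\|+\|D\Phi x\|\lesssim|x|\qquad\text{for all }x\in\mathcal H_j.
\end{align}

\step{1} This step proves
\begin{align}\label{e:cs}
 |(L\Phi x,L\Phi x')|\lesssim(h_i/h_j)^{1/2}|x|\,|x'|
 \qquad\text{for }x\in\mathcal H_j,\ x'\in\mathcal H_i,\ i\ge j.
\end{align}
For $i\le j+2g_0$ this follows from \eqref{e:level}. Let $i>j+2g_0$ and
$w:=\Phi x'$. The function $w$ is supported in simplices of $\tri$ of generation
at least $i-g_0$, while $\Phi(1-\Lambda)x$ is supported in those of generation
at most $j+g_0$. Hence only $v:=\Phi\Lambda x$ contributes. This function is a
piecewise polynomial on $\mathcal U_j$. An integration by parts on each
$K\in\mathcal U_j$, inverse estimates for $v$, and the trace inequality
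$\|w\|_{L^2(\partial K)}^2\lesssim h_j^{-1}\|w\|_{L^2(K)}^2
+\|w\|_{L^2(K)}\|Dw\|_{L^2(K)}$ give
\[
 |(Lv,Lw)|\lesssim\|Dv\|\big(h_j^{-1}\|w\|+h_j^{-1/2}\|w\|^{1/2}\|Dw\|^{1/2}\big).
\]
This and \eqref{e:level} prove \eqref{e:cs}.

\step{2} By \eqref{e:cs} and Schur's test, the operator
$\Phi^*\Phi-\Phi^*P\Phi$ of the form $(L\Phi\bullet,L\Phi\bullet)$ is uniformly
bounded. Its blocks with $|i-j|>J$ contribute $\lesssim h_J^{1/2}$ in norm. The
remaining part has bandwidth $J+4g_0$ by (T1) and \eqref{e:dist}, because only
functions with overlapping supports interact.

In setting (I), $Z$ is a finite-dimensional space of polynomials. An integration
by parts on $\Omega$ therefore shows
$|b(z,w)|\lesssim\|z\|_V\|w\|^{1/2}\|w\|_{H^1(\Omega)}^{1/2}$ for $z\in Z$.
Thus $\|P\Phi x\|_V\lesssim h_j^{1/2}|x|$ on $\mathcal H_j$. Up to an error
$\lesssim h_J^{1/2}$, the operator $\Phi^*P\Phi$ couples only generations at
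most $J$, and these form a fixed finite subset of $\mathfrak F$. This proves the
first assertion.

\step{3} Define $I_jv\in V_h(\tri^j)$ as follows. At each Lagrange node, except
for the boundary nodes in setting (II), take the value of the $L^2$ projection
of $v$ onto $P_{k+1}$ on some simplex of $\tri^j$ that contains the node. With
$I_{-1}:=0$, any $v\in V_h(\tri)$ is the finite sum of the functions
$v_j:=(I_j-I_{j-1})v\in V_h(\tri^j)$.

If a node of $\tri^j$ lies in no simplex of $\tri^j$ of generation $j$, the
simplices that contain it are the same in $\tri^{j-1}$, $\tri^j$, and $\tri$.
Then $v_j$ vanishes at this node. Assign every other node to one $K\in\tri^j$ of
generation $j$ that contains it. This splits $v_j$ into functions $v_K\in V_K$.

Extend $v$ boundedly to $H^1(\R^d)$, by zero in setting (II). The function $v_K$
depends only on the values of $v$ in a ball $Q_K\supseteq K$ of radius
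$\approx h_j$, and $|v_K|_K\lesssim h_j^{-1}\|v\|_{L^2(Q_K)}$. This suffices for
$j=0$. For $j\ge1$ it improves to
\[
 |v_K|_K\lesssim h_j^{-1}\min_{p\in P_1}\|v-p\|_{L^2(2Q_K)}.
\]
Indeed, $I_j$ and $I_{j-1}$ reproduce affine functions on $K$, unless $Q_K$
meets $\partial\Omega$ in setting (II). In that case $v$ vanishes on a ball of
comparable radius in $2Q_K\setminus\Omega$, whence
$\|p\|_{L^2(2Q_K)}\lesssim\|v-p\|_{L^2(2Q_K)}$.

Let $v^{(j)}$ be the Fourier truncation of $v$ to frequencies
$|\omega|\le h_j^{-1}$. The Bramble--Hilbert lemma, the bounded overlap of the
balls of one generation, and Plancherel's theorem show
\begin{align*}
 \sum_{\gen(K)\ge1}|v_K|_K^2
 &\lesssim\sum_{j\ge1}\Big(h_j^{-2}\|v-v^{(j)}\|_{L^2(\R^d)}^2
      +h_j^2\|D^2v^{(j)}\|_{L^2(\R^d)}^2\Big)\\
 &\approx\int_{\R^d}\sum_{j\ge1}\min\{h_j^{-2},h_j^2|\omega|^4\}\,
      |\widehat v(\omega)|^2\,d\omega
 \lesssim\|Dv\|_{L^2(\R^d)}^2.\qedhere
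\end{align*}
\end{proof}

\begin{lemma}[almost locality]\label{l:almost}
The family $\Phi^*X\Phi$ is almost local.
\end{lemma}

\begin{proof}
The self-adjoint operator $W:=\Phi\Lambda\Phi^*$ is uniformly bounded, maps into
$V_h(\tri)$, and vanishes on $V_h(\tri)^\perp$. For $v=\Phi\Lambda x$ as in
Lemma~\ref{l:frame},
\[
 \|v\|_V^2\le|x|\,|\Lambda\Phi^*v|\lesssim\|v\|_V\langle Wv,v\rangle^{1/2}.
\]
Hence the spectrum of $W$ lies in a fixed set $\{0\}\cup[c_1,c_2]$ with $c_1>0$,
and $G=\chi(W)$ for the indicator function $\chi$ of $[c_1,c_2]$.

Consider the families that are limits, uniformly in $\tri$, of non-commutative
polynomials in $W$ and $P$ with coefficients independent of $\tri$. They form an
algebra that is closed under uniform limits. Since $\chi$ is continuous on
$\{0\}\cup[c_1,c_2]$, the Weierstrass theorem shows that this algebra contains
$G$. By Lemma~\ref{l:rel}(a) and the same argument, it contains $(PGP)^+$, and
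hence $X$.

For any monomial $X'$ in $W$ and $P=P^2$, the operator $\Phi^*X'\Phi$ is a
product of factors $\Phi^*\Phi$, $\Phi^*P\Phi$, and $\Lambda$. It is almost
local by Lemma~\ref{l:frame}, and the assertion follows by uniform
approximation.
\end{proof}

\subsection{Localization of the error estimator}

For $K\in\mathfrak F$, define the local best-approximation error
\[
 e^2(K):=\min_{p\in P_{k+1}(K)}\|D(\alpha-p)\|_{L^2(K)}^2+\mu^2(K)+\osc^2(K).
\]
It does not depend on any triangulation, and it is subadditive. If the simplices
in $\mathcal S\subseteq\mathfrak F$ have disjoint interiors and each lies in a
simplex of $\tri$, then
\begin{align}\label{e:subadd}
 e(\mathcal S)\le e(\tri).
\end{align}

\begin{theorem}[localization]\label{t:local}
There is a constant $C_{\rm loc}$ and, for every $0<\varepsilon<1$, a radius
$r=r(\varepsilon)$ such that all $\tri\in\TT$ and $\mathcal S\subseteq\tri$
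satisfy
\begin{align}\label{e:local}
 \lambda(\tri,\mathcal S)\le C_{\rm loc}\,e(\mathcal N_r(\mathcal S))
   +\varepsilon\,e(\tri).
\end{align}
Moreover, $\err(\tri)\approx\eta(\tri)\approx e(\tri)$.
\end{theorem}

\begin{proof}
\step{1} This step follows Veeser \cite{Vee16}. Let $p$ be the piecewise
polynomial that attains the minimum in $e(K)$ and has the same mean as $\alpha$
on each $K\in\tri$. Let $v\in V_h(\tri)$ be its nodal average, with zero boundary
values in setting (II). On each simplex, the standard averaging estimate bounds
the contribution to $\tn{p-v}_\tri^2$ by the scaled jumps
$h_K^{-1}\|[p]\|_{L^2(E)}^2$ on the faces $E$ that meet it. Boundary faces count
only in setting (II). Since $[p]=[p-\alpha]$, the trace and Poincar\'e
inequalities show that $y:=\alpha-v$ satisfies
\[
 h_K^{-1}\|y\|_{L^2(K)}+\|Dy\|_{L^2(K)}\lesssim e(\mathcal N_{g_0}(\{K\}))
 \qquad\text{for all }K\in\tri.
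\]
Distribute each hat function of $\tri$ equally among the simplices at its
vertex. This gives a partition of unity $(\chi_K)_{K\in\tri}$ with
$\chi_Ky\in H_K$. The vector $x:=(\chi_Ky)_{K\in\tri}$ in the second summand of
$\mathcal H$ satisfies
\begin{align}\label{e:x}
 \Phi x=y\qquad\text{and}\qquad
 |\chi_Ky|_K\lesssim e(\mathcal N_{2g_0}(\{K\})).
\end{align}

\step{2} The bubble function technique \cite{Ver96} provides $\psi_K\in H_K$
with $|\psi_K|_K\le1$, $\Res(\psi_K)\ge0$, and
$\lambda(\tri,K)\lesssim\Res(\psi_K)+\osc(\mathcal N_{g_0}(\{K\}))$. The vector
$x':=(\lambda(\tri,K)\psi_K)_{K\in\mathcal S}$ satisfies
$|x'|\le\lambda(\tri,\mathcal S)$. Summation over $\mathcal S$, \eqref{e:res},
and $\alpha-\alpha_\tri=X\Phi x$ lead to
\[
 \lambda^2(\tri,\mathcal S)\lesssim|\langle X\Phi x,\Phi x'\rangle|
  +\lambda(\tri,\mathcal S)\,e(\mathcal N_{g_0}(\mathcal S)).
\]
By Lemma~\ref{l:almost}, $\Phi^*X\Phi$ is within any $\varepsilon'\le1$ of an
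operator of bandwidth $r'=r'(\varepsilon')$. The norm of that operator is
bounded independently of $\varepsilon'$. Therefore \eqref{e:x} implies
\[
 |\langle X\Phi x,\Phi x'\rangle|\lesssim
 \big(e(\mathcal N_{r'+2g_0}(\mathcal S))+\varepsilon'e(\tri)\big)\,
 \lambda(\tri,\mathcal S)
\]
with a constant independent of $\varepsilon'$. This proves \eqref{e:local}.

\step{3} The choice $\mathcal S=\tri$ gives $\eta(\tri)\lesssim e(\tri)$. The
bound $\|D(\alpha-\alpha_\tri)\|\lesssim\|L(\alpha-\alpha_\tri)\|$ gives
$e(\tri)\lesssim\err(\tri)$, and Lemma~\ref{l:rel}(b) completes the
equivalence.
\end{proof}

\subsection{Uniform error reduction}

The next lemma is the usual consequence of estimator reduction and orthogonality
\cite{CKNS08,CFPP14,CR17}. By \eqref{e:subadd}, the sequence
$e_\ell:=e(\tri_\ell)$ is non-increasing.

\begin{lemma}[uniform reduction]\label{l:reduction}
For every $\delta>0$ there is $\ell_0\in\mathbb N$, independent of the data,
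such that $e_{\ell+\ell_0}\le\delta e_\ell$ for all $\ell$.
\end{lemma}

\begin{proof}
Let $\widetilde\lambda$ be the estimator on $\tri_{\ell+1}$ evaluated with
$\sigma_\ell$ in place of $\sigma_{\ell+1}$. No new jumps appear, and a
bisection reduces $h_K$ by the factor $2^{-1/d}$. Hence
\[
 \widetilde\lambda^2\le\lambda_\ell^2
  -(1-2^{-1/d})\,\lambda^2(\tri_\ell,\tri_\ell\setminus\tri_{\ell+1}).
\]
In case (A),
$\lambda^2(\tri_\ell,\mathcal M_\ell)\ge\theta\eta_\ell^2/(1+\kappa)$ and
$\mu_{\ell+1}\le\mu_\ell$. In case (B),
$\mu_\ell^2-\mu_{\ell+1}^2\ge(1-\rho)\kappa\eta_\ell^2/(1+\kappa)$. In both
cases, $\widetilde\lambda^2+\mu_{\ell+1}^2\le q_0\eta_\ell^2$ with a fixed
$q_0<1$. Inverse estimates and the Pythagoras theorem for the nested spaces give
\[
 |\lambda_{\ell+1}-\widetilde\lambda|^2\lesssim\|\sigma_{\ell+1}-\sigma_\ell\|^2
 \le2(\err_\ell^2-\err_{\ell+1}^2).
\]
Young's inequality yields
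$\eta_{\ell+1}^2\le q\eta_\ell^2+C'(\err_\ell^2-\err_{\ell+1}^2)$ with $q<1$.
Summation and Theorem~\ref{t:local} show
$\sum_{j\ge\ell}e_j^2\lesssim e_\ell^2$. By monotonicity,
$\ell_0e_{\ell+\ell_0}^2\lesssim e_\ell^2$ for every $\ell_0$.
\end{proof}

\subsection{Proof of instance optimality}\label{ss:proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Theorem~\ref{t:local} shows $e_\ell\lesssim\lambda_\ell$ in case (A) and
$e_\ell\lesssim\mu_\ell$ in case (B). Fix $0<\delta<1$, independent of the data,
so small that
\begin{equation}\label{e:delta}
\begin{aligned}
 (2C_{\rm loc}+1)\,\delta e_\ell&\le\sqrt{1-\theta}\,\lambda_\ell
   &&\text{in case (A)},\\
 \delta^2e_\ell^2&\le c_D\,\rho\mu_\ell^2&&\text{in case (B)}.
\end{aligned}
\end{equation}
Take $r=r(\delta)$ from Theorem~\ref{t:local} and $\ell_0$ from
Lemma~\ref{l:reduction}. Let $\tri\in\TT$ be arbitrary, and call a level $\ell$
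\emph{early} if $e(\tri)<\delta e_\ell$.

\step{1} Let $\ell$ be an early level of case (A) and define
\[
 \mathcal R_\ell:=\tri_\ell\cap\Bis(\tri)\cap\Bis(\tri_{\ell+\ell_0}).
\]
A simplex of $\tri_\ell\setminus\mathcal R_\ell$ lies in a simplex of $\tri$ or
belongs to $\tri_{\ell+\ell_0}$. Hence \eqref{e:subadd} gives
\[
 e(\tri_\ell\setminus\mathcal R_\ell)\le e(\tri)+e_{\ell+\ell_0}\le2\delta e_\ell.
\]
The set $\mathcal S:=\tri_\ell\setminus\mathcal N_r(\mathcal R_\ell)$ satisfies
$\mathcal N_r(\mathcal S)\subseteq\tri_\ell\setminus\mathcal R_\ell$. By
\eqref{e:local} and \eqref{e:delta},
$\lambda^2(\tri_\ell,\mathcal S)\le(1-\theta)\lambda_\ell^2$, that is,
\begin{align}\label{e:bulk}
 \theta\lambda_\ell^2\le\lambda^2(\tri_\ell,\mathcal N_r(\mathcal R_\ell)).
\end{align}
The minimality of $\mathcal M_\ell$ and \eqref{e:ball} imply
$\card(\mathcal M_\ell)\lesssim\card(\mathcal R_\ell)$.

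\step{2} If $K\in\mathcal R_\ell$, then the last level $j$ with $K\in\tri_j$
satisfies $\ell\le j<\ell+\ell_0$. Each $K\in\Bis(\tri)$ therefore belongs to at
most $\ell_0$ of the sets $\mathcal R_\ell$, and so
\begin{align}\label{e:count}
 \sum_{\ell\text{ early, case (A)}}\card(\mathcal M_\ell)\lesssim\ell_0\,n(\tri).
\end{align}

\step{3} Suppose that all levels $j<\ell$ are early. If case (B) occurs among
them, let $t=\rho\mu_j^2$ be the tolerance on the last such level $j$. By
\eqref{e:delta}, $\mu^2(\tri)\le e^2(\tri)\le c_Dt$, so
$n(\mathcal D(t))\lesssim n(\tri)$. The tolerances decrease, so $\mathcal D(t)$
refines all earlier data approximations.

An overlay with $\mathcal D(t')$ is obtained by repeated calls of
$\mathtt{Refine}$ that mark the current simplices in $\Bis(\mathcal D(t'))$. All
overlays before level $\ell$ together thus mark only members of
$\Bis(\mathcal D(t))$, each at most once. This, \eqref{e:count}, and (T3) prove
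\[
 n(\tri_\ell)\le C_1n(\tri)
\]
with a constant $C_1$ independent of the data, of $\tri$, and of $\ell$.

\step{4} Let $(C_1+1)n(\tri)\le n(\tri_\ell)$. If $n(\tri)=0$, then
$e_\ell\le e_0=e(\tri)$. Otherwise $n(\tri_\ell)>C_1n(\tri)$, so by Step~3 some
level $j<\ell$ is not early. Then $e_\ell\le e_j\le e(\tri)/\delta$. The
equivalence $\err\approx e$ concludes the proof.
\end{proof}

\begin{remark}[optimal rates]
Let $s>0$ and
$M_s:=\sup_{N\in\mathbb N_0}(1+N)^s\min_{n(\tri)\le N}\err(\tri)<\infty$.
Theorem~\ref{t:main} implies $n(\tri_\ell)^s\err(\tri_\ell)\lesssim M_s$, with a
constant that depends on $s$. This rate bound also holds, for all $\theta<1$ and
$\kappa>0$, if Assumption~\ref{as:data} is replaced by the rate assumption (B1)
of \cite{Sch16} in the form $n(\mathcal D(t))\lesssim M_s^{1/s}t^{-1/(2s)}$.

Indeed, for $e_\ell>0$ choose $\tri$ with $e(\tri)<\delta e_\ell$ and
$n(\tri)\lesssim(M_s/e_\ell)^{1/s}$. All levels $j<\ell$ are early, so
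\eqref{e:count} applies. The tolerances on these levels decrease at least by the
factor $\rho$ and are $\gtrsim e_\ell^2$. The overlays therefore mark
$\lesssim(M_s/e_\ell)^{1/s}$ simplices in total, and (T3) gives the bound.
\end{remark}

\subsection{Maximum marking}

The counting argument also applies to the unmodified maximum strategy. Each
level is now weighted with its share of the energy decrease, as in the rate
analysis of \cite{Li26}.

\begin{theorem}[instance optimality of maximum marking]
Consider the Poisson problem in setting (II) with $L=\nabla$, $\varphi=0$,
$k=0$, and any $d\ge2$. For $0<\vartheta\le1$, let $\mathcal M_\ell$ consist of
all $K\in\tri_\ell$ with
$\lambda(\tri_\ell,K)\ge\vartheta\max_{K'\in\tri_\ell}\lambda(\tri_\ell,K')$.
Refine each marked simplex by a fixed number of generations, large enough to
create a vertex in the relative interior of each of its faces, and complete the
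mesh. Then the conclusion of Theorem~\ref{t:main} holds.
\end{theorem}

\begin{proof}
For this refinement, discrete efficiency \cite[Section~4.2]{Li26} bounds
$\lambda^2(\tri_j,\mathcal M_j)$ by a multiple of the decrease of
$\|\nabla(\alpha-\alpha_j)\|^2+\|h_{\tri_j}g\|^2$ from level $j$ to level $j+1$.
Hence
\begin{align}\label{e:cumulative}
 \sum_{j\ge\ell}\lambda^2(\tri_j,\mathcal M_j)\lesssim e_\ell^2.
\end{align}
Choose $\delta$ and $r$ as in Subsection~\ref{ss:proof} with $\theta=1/2$. For
an early level $\ell$, let $\ell^+$ be the first level with
$e_{\ell^+}\le\delta e_\ell$, and set
$\mathcal R_\ell:=\tri_\ell\cap\Bis(\tri)\cap\Bis(\tri_{\ell^+})$. If there is
no such level, set $\ell^+=\infty$ and omit the last set. Step~1 above again
gives \eqref{e:bulk}. Therefore
$e_\ell^2\lesssim\card(\mathcal R_\ell)\max_K\lambda^2(\tri_\ell,K)$, and the
marking rule implies
\[
 \card(\mathcal M_\ell)\lesssim\card(\mathcal R_\ell)\,
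   \lambda^2(\tri_\ell,\mathcal M_\ell)/e_\ell^2.
\]
Fix a simplex $K$ that occurs in these sets, and let $i$ be the first level with
$K\in\mathcal R_i$. Every $\ell$ with $K\in\mathcal R_\ell$ satisfies
$i\le\ell<i^+$, and so $e_\ell>\delta e_i$. By \eqref{e:cumulative}, the weights
$\lambda^2(\tri_\ell,\mathcal M_\ell)/e_\ell^2$ of these levels sum to
$\lesssim\delta^{-2}$. Thus
$\sum_{\ell\text{ early}}\card(\mathcal M_\ell)\lesssim n(\tri)$. A fixed number
of generations changes only the constant in (T3), and Steps~3 and~4 conclude the
proof.
\end{proof}

\end{document}
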